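\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\st}{\mathrm{s}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\reg}{\operatorname{reg}}

\begin{document}

\title[Stable cohomology]{Stable cohomology of projective linear groups}
\author{Claude}
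\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the stable cohomology of $\PGL_n(\CC)$ for every $n$, and that of the simple groups $\PSL_n(\FF_q)$, $q\equiv 1 \bmod n^2$, at every prime not dividing $q$. In positive degrees only the Brauer class survives. We also extend Saltman's vanishing theorems for the center of the generic division algebra: on a smooth projective model, integral cohomology modulo coniveau two is torsion free in every degree.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}\label{sIntro}

Let $G$ be a complex reductive group, possibly finite. Choose a representation $V$ and an invariant open subset $V^\circ$, with complement of codimension at least two, such that $V^\circ\to Y=V^\circ/G$ is a $G$-torsor. Put $K=\CC(Y)$. For a finitely generated field $F$ over $\CC$ and an abelian group $A$ we write
\[
H^i(F,A)=\varinjlim_U H^i(U(\CC),A),
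\]
the limit being taken over smooth varieties with function field $F$. For torsion $A$ this is Galois cohomology. A $G$-torsor $T$ over $F$ spreads out over some $U$, so a class $\xi\in H^i(\B G,A)$ has a value $\xi(T)\in H^i(F,A)$. The values on the generic torsor over $K$ form the \emph{stable cohomology} $H^i_{\st}(G,A)$. For torsion $A$, those with zero residue at every divisorial valuation of $K$ form the \emph{unramified cohomology} $H^i_{\nr}(G,A)\subset H^i_{\st}(G,A)$.

Every torsor over $F$ is the fibre over an $F$-point of any prescribed dense open subset of $Y$, see \cite{GMS}. Hence a class which vanishes on the generic torsor vanishes on all torsors. Likewise, a class which is unramified on the generic torsor has only unramified values. Indeed, by \cite{B-O} it gives a global section, on a smooth compactification of $Y$, of the Zariski sheaf $\cH^i(A)$ associated with $U\mapsto H^i(U(\CC),A)$.

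\medskip

Bogomolov, Petrov and Tschinkel conjecture that the unramified cohomology of a finite simple group vanishes in positive degrees \cite[Conjecture 1.1]{BPT}. In degree two this is known by \cite{BMP} and \cite{Ku}. Many cases of Lie type are treated in \cite{BPT}, mainly over the ground field $\overline{\FF}_q$. For alternating groups the conjecture is proved in \cite{B-P}, the stable cohomology at odd primes is computed by Bogomolov and B\"ohning \cite{B-B}, and the invariant fields are now known to be rational \cite{STZ}.

The method of \cite{B-B} needs, as an input, the vanishing of the unramified cohomology of the group and of its iterated centralizers. For $\PSL_n(\FF_q)$, at a prime dividing $\gcd(n,q-1)$, this input is not available. There one meets the rationality problem for $\PGL_n(\CC)$, that is, for the center of the generic division algebra of degree $n$. What is known for arbitrary $n$ in low degrees is the following. We write $N^cH^i$ for the classes which vanish outside a closed subset of codimension at least $c$.

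\begin{theorem}[Saltman \cite{Sa85}, \cite{Sa97}]\label{tSaltman}
Let $X$ be a smooth projective variety stably birational to $V/\PGL_n$. Then the unramified Galois cohomology of $\CC(X)$ with coefficients in $\QQ/\ZZ$ vanishes in degrees two and three. Equivalently, by \cite{CT-V}, the groups $H^i(X,\ZZ)/N^2H^i(X,\ZZ)$ are torsion free for $i=3,4$.
\end{theorem}

We prove three statements which hold in all degrees.

\begin{itemize}
\item[(A)] For all $n$ and $m$, $H^i_{\st}(\PGL_n,\ZZ/m)=0$ for $i\ne 0,2$ (Corollary \ref{cPGL}). The stable cohomology of each of the groups $\SL_n/\mu_d$ and $\Sp_n/\mu_2$ is detected by finite abelian subgroups, and has no nonzero unramified class of positive degree (Theorem \ref{tDetection}).
\item[(B)] For $X$ as in Theorem \ref{tSaltman}, $H^i(X,\ZZ)/N^2H^i(X,\ZZ)$ is torsion free for every $i$ (Theorem \ref{tConiveau}).
\item[(C)] If $q\equiv1\bmod n^2$ and $\ell\nmid q$, the stable cohomology of $\PSL_n(\FF_q)$ modulo $\ell$ is concentrated in degrees $0$ and $2$, and the conjecture above holds for this group at $\ell$ (Theorem \ref{tFinite}).
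\end{itemize}

For prime $n$ the stable cohomology of $\PGL_n$ is treated by Tezuka and Yagita \cite{T-Y}, starting from the cohomology ring of $\B\PGL_n$. That ring has not been computed for general $n$, and we do not use it.

These results do not settle the rationality problem for $\PGL_n$, nor do they show that all unramified Galois cohomology of $\CC(X)$ vanishes. There are invariants of central simple algebras which do not come from $H^*(\B\PGL_n)$; by (A), the degree four invariant of \cite{RST} is one. For the finite groups, we leave open the defining characteristic and the primes with $0<v_\ell(q-1)\le v_\ell(n)$.

The starting point is that a Brauer class of a function field lifts to an \emph{integral} class $u$. A $\PGL_n$-torsor therefore becomes, topologically and on a small open set, the projectivization of a vector bundle, and the Chern classes of this bundle are determined by $u$. The generic vanishing of topological twists is also observed in \cite[Section 3]{Er}. Rational lifts of Brauer classes, and the integrality conditions which the index imposes on them, are familiar from work on the period-index problem, see \cite{A-W}, \cite{Ho}. For (B) and (C) we must also control secondary (Chern--Simons) classes. We do this with differential characters and with the divided powers in Milnor $K$-theory studied by Kahn \cite{Ka} and Vial \cite{Vi}.

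\medskip

The following lemmas are used throughout. For $a\in F^*$ we also write $a$ for its winding class in $H^1(F,\ZZ)$. We fix compatible roots of unity $\zeta_d$ and identify $\mu_d$ with $\ZZ/d$. All constructions extend factor by factor to \'etale $F$-algebras.

\begin{lemma}\label{lIntegral}
Let $F$ be a finitely generated field over $\CC$.
\begin{enumerate}
\item The groups $H^i(F,\ZZ)$ are torsion free, $H^i(F,A)=H^i(F,\ZZ)\otimes A$, and $H^i(F,\ZZ/m)=K_i^M(F)/m$.
\item If $v\in H^*(F,\ZZ)$ has positive even degree, then $v^{[j]}:=v^j/j!$ is an integral class.
\item Let $u\in H^2(F,\ZZ)$, and suppose that $u \bmod d$ is the class of a central simple algebra of degree $n$. Then $\gcd(n,d^j)\,u^{[j]}/d^j$ is an integral class.
\end{enumerate}
\end{lemma}

\begin{proof}
The last assertion of (1) is the norm residue theorem \cite{Vo}. It implies that the sheaves $\cH^i(\ZZ)$ on a smooth variety are torsion free \cite[Th\'eor\`eme 3.1]{CT-V}. The rest of (1) follows by universal coefficients.

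For (2), write $v$ modulo $j!$ as a sum of symbols. Each symbol has square zero, because $a\cup a$ is a torsion class.

For (3), let $L$ be a maximal \'etale subalgebra of the algebra. Then $u_L=db$ for some $b\in H^2(L,\ZZ)$, and the transfer of $b^{[j]}$ is $n\,u^{[j]}/d^j$. The class $u^{[j]}$ is integral as well.
\end{proof}

In particular, passing from coefficients $\ZZ/m$ to $\QQ/\ZZ$ or to $\CC/\ZZ$ is injective on $H^i(F,-)$. The next lemma is the argument of \cite{CT-V} for $i=4$, in any degree.

\begin{lemma}\label{lConiveau}
Let $Z$ be a smooth variety which receives a dominant morphism from the complement of a closed subset of codimension at least two in an affine space. For $i\ge2$ there is an injection
\[
\iota:\ \bigl(H^i(Z,\ZZ)/N^2H^i(Z,\ZZ)\bigr)_{\mathrm{tors}}\longrightarrow H^0(Z,\cH^{i-1}(\QQ/\ZZ))\subset H^{i-1}(\CC(Z),\QQ/\ZZ),
\]
compatible with pull-back. If $x$ is the Bockstein of $e\in H^{i-1}(Z,\QQ/\ZZ)$, then $\iota(x)=\pm e$.
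\end{lemma}

\begin{proof}
With rational coefficients, pull-back along a dominant morphism is injective at the generic point: restrict to a multisection and take the transfer. By purity and homotopy invariance it follows that $H^0(Z,\cH^{i-1}(\QQ))=0$. Since $\cH^{i-1}(\ZZ)$ is torsion free, the coefficient sequence gives
\[
H^0(Z,\cH^{i-1}(\QQ/\ZZ))\simeq H^1(Z,\cH^{i-1}(\ZZ))_{\mathrm{tors}}.
\]
A class which is torsion modulo $N^2$ lies in $N^1$ by Lemma \ref{lIntegral}, and the Bloch--Ogus spectral sequence embeds $N^1H^i/N^2H^i$ in $H^1(Z,\cH^{i-1}(\ZZ))$. This defines $\iota$. For the last assertion, lift $e$ Zariski locally to rational classes. Their differences form a \v{C}ech cocycle which represents $\pm x$.
\end{proof}

We now recall differential characters, see \cite{C-S}, \cite{Ba-Be}. We take them with values in $\CC/\ZZ$, graded so that an element of $\widehat H^i$ has an underlying class in $H^i(-,\ZZ)$ and a complex $i$-form as curvature. Put $\widehat H^*(F)=\varinjlim_U\widehat H^*(U(\CC))$.

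\begin{itemize}
\item[(D1)] $\widehat H^*(F)$ is a graded commutative ring. The \emph{flat} elements, those of curvature zero, form the group $H^{*-1}(F,\CC/\ZZ)$ and include all torsion elements. The product of a flat element with $y$ is its cup product with the underlying class of $y$. The underlying class of a flat element is torsion, so by Lemma \ref{lIntegral} the product of two flat elements is zero.
\item[(D2)] There are transfers for \'etale algebras, satisfying base change and the projection formula.
\item[(D3)] For reductive $G$, a class $x\in H^{2j}(\B G,\ZZ)$ has a unique natural lift $\hat x$, defined on $G$-bundles with connection, whose curvature is the Chern--Weil form. By uniqueness, $x\mapsto\hat x$ is compatible with sums, products, group homomorphisms, and transfers from subgroups of finite index. If $x$ is the Bockstein of $e\in H^{2j-1}(\B G,\QQ/\ZZ)$, then $\hat x=\pm e$.
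\item[(D4)] The group $\widehat H^2$ classifies line bundles with connection. The map $a\mapsto \frac1{2\pi i}\log a\in\widehat H^1(F)$ satisfies the Steinberg relation \cite{De}, and so defines a ring homomorphism $\reg:K^M_*(F)\to\widehat H^*(F)$. By Kummer theory, the elements of $\widehat H^2(F)$ killed by $d$ are the $\reg\{\zeta_d,c\}$ with $c\in F^*$.
\end{itemize}

\begin{lemma}\label{lFlat}
If $M$ is a flat vector bundle with finite monodromy, then $\hat c_j(M)=0$ in $\widehat H^{2j}(F)$ for $j\ge2$.
\end{lemma}

\begin{proof}
Let $G$ be the monodromy group. The class $c_j\in H^{2j}(\B G,\ZZ)$ is the Bockstein of some $e$, and on $Y=V^\circ/G$ it is algebraic of codimension $j\ge 2$. By Lemma \ref{lConiveau}, $e$ vanishes on the generic torsor, hence on every torsor. Now apply (D3).
\end{proof}

\section{Detection by finite abelian subgroups}\label{sDetection}

Let $\widetilde G=\SL_n$ and $d\mid n$, or let $\widetilde G=\Sp_n\subset\SL_n$, with $n$ even, and $d=2$. Put $G=\widetilde G/\mu_d$, and let $\alpha\in H^2(\B G,\ZZ/d)$ be the class of this central extension. Its value on a torsor is the Brauer class of an algebra of degree $n$.

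\begin{theorem}\label{tDetection}
For every $m$, the stable cohomology $H^*_{\st}(G,\ZZ/m)$ vanishes in odd degrees and is detected by finite abelian subgroups of $G$. Moreover $H^i_{\nr}(G,\ZZ/m)=0$ for all $i>0$.
\end{theorem}

Consider the group $\widehat G=(\widetilde G\times\CC^*)/\mu_d$, where $\mu_d$ is embedded by $\zeta\mapsto(\zeta,\zeta^{-1})$. It has the representation $E:(g,z)\mapsto zg$ and the character $\cN:(g,z)\mapsto z^d$. The map $\widehat G\to G\times\CC^*$ is a central extension by $\mu_d$. With the appropriate sign for $\alpha$, a topological $G$-bundle and a line bundle $\cN$ therefore come from a $\widehat G$-bundle exactly when $c_1(\cN)\equiv\alpha \bmod d$.

\begin{lemma}\label{lPolynomial}
Let $\xi\in H^i(\B G,\ZZ/m)$. If $i$ is odd, all values of $\xi$ are zero. If $i=2j$, there is a number $\lambda\in\QQ$ with the following property. For every torsor $T$ over $F$ and every lift $u\in H^2(F,\ZZ)$ of $\alpha(T)$, the class $\lambda u^{[j]}$ is integral and reduces to $\xi(T)$ modulo $m$.
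\end{lemma}

\begin{proof}
Apply the Leray--Hirsch theorem to $\B\widetilde G\to\B\widehat G\to\B\CC^*$. It shows that $H^*(\B\widehat G,\ZZ)$ is torsion free and generated by $c_1(\cN)$ and the $c_k(E)$. So the pull-back of $\xi$ to $\B\widehat G$ is the reduction of an integral polynomial in these classes.

A lift $u$ exists by Lemma \ref{lIntegral}. On a small enough $U$, the torsor $T$ then lifts to a topological $\widehat G$-bundle with $c_1(\cN)=u$. Over a finite extension of $F$ which splits $T$, the bundle $E$ is a sum of $n$ copies of one line bundle, whose $d$-th power is $\cN$. Restriction to a finite extension is injective on the torsion free ring $H^*(F,\ZZ)$. Hence
\[
c_k(E)=\binom nk (u/d)^k .
\]
Substitute this into the polynomial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tDetection}]
Let $\xi$ have degree $2j>0$. Put $g=\gcd(n,d^j)$ and $d_k=\gcd(n,d^k)/\gcd(n,d^{k-1})$. Then $d_k\mid d$ and $g=d_1\cdots d_j$. Write
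\[
\CC^n=\CC^{d_1}\otimes\dots\otimes\CC^{d_j}\otimes\CC^{n/g}.
\]
Choose matrices $A_k,B_k$ of finite order acting on the $k$-th factor, with commutator $\zeta_{d_k}$. We may take them in $\widetilde G$. For $\SL_n$, rescale them by roots of unity. For $\Sp_n$, take the first pair in $\Sp_2$ and the others orthogonal. Their images generate a finite abelian subgroup of $G$.

Using these elements as monodromies on $(\CC^*)^{2j}$, we get a torsor $T_0$ over $\CC(a_1,b_1,\dots,a_j,b_j)$. The class $\alpha(T_0)$ is given by the commutator pairing. After inverting the $B_k$ if necessary, it has the lift
\begin{equation}\label{eTest}
u_0=\sum_{k=1}^j\frac d{d_k}\,a_k\cup b_k,\qquad\text{with}\qquad u_0^{[j]}=\frac{d^j}{g}\,a_1\cup b_1\cup\dots\cup a_j\cup b_j .
\end{equation}
The product of the $2j$ coordinates has iterated residue $\pm1$. So, for $\lambda$ as in Lemma \ref{lPolynomial}, the number $c=\lambda d^j/g$ is an integer. If $\xi(T_0)$ is zero, or merely unramified, then $m\mid c$. On the other hand, for every torsor $T$,
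\[
\xi(T)=c\cdot\frac{g\,u^{[j]}}{d^j}\ \bmod m ,
\]
and the second factor is integral by Lemma \ref{lIntegral}(3). Thus $m\mid c$ implies that $\xi$ is zero in stable cohomology.
\end{proof}

\begin{corollary}\label{cPGL}
We have $H^2_{\st}(\PGL_n,\ZZ/m)\simeq\ZZ/\gcd(m,n)$, and $H^i_{\st}(\PGL_n,\ZZ/m)=0$ for $i\neq0,2$.
\end{corollary}

\begin{proof}
Here $d=d_1=n$ and $d_k=1$ for $k\ge2$. So $a_1\cup b_1$ is a second lift of $\alpha(T_0)$. Its square is zero, and Lemma \ref{lPolynomial} gives $\xi(T_0)=0$ when $j\ge2$. In degree two, $H^2(\B\PGL_n,\ZZ/m)=\mathrm{Hom}(\ZZ/n,\ZZ/m)$, and a homomorphism $\phi$ has the value $\phi(1)\,a_1\cup b_1$ on $T_0$.
\end{proof}

\section{Secondary classes and generic matrices}\label{sSecondary}

The aim of this section is the following extension of Theorem \ref{tSaltman}.

\begin{theorem}\label{tConiveau}
Let $X$ be a smooth projective variety stably birational to $V/\PGL_n$. Then $H^i(X,\ZZ)/N^2H^i(X,\ZZ)$ is torsion free for every $i$. In particular, every torsion class in $H^*(X,\ZZ)$ is supported in codimension two, and every class of positive degree in $H^*(X,\ZZ/m)$ is supported on a divisor.
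\end{theorem}

The proof of Lemma \ref{lPolynomial} gave polynomial relations among the classes $c_k(E)$. We need to know that these relations persist for the characters $\hat c_k(E)$. The next proposition proves this in a form which also serves for the finite groups.

Give the variable $c_k$ the weight $k$. For a polynomial $Q$ in $c_1,\dots,c_n$ which is homogeneous of weight $j$, put
\[
\nu(Q)=Q\left(\tbinom n1,\dots,\tbinom nn\right),
\]
and let $\kappa(Q)$ be the coefficient of the monomial $c_j$. Thus $\kappa(Q)=0$ if $j>n$.

\begin{proposition}\label{pSecondary}
Let $L$ be an \'etale $F$-algebra of degree $n$, and let $\pi$ be the corresponding covering. Let $\cL$ be a line bundle with connection over $L$ such that
\[
d\,\hat c_1(\cL)=\pi^*\reg(u)
\]
for some $d\ge1$ and some $u\in K_2(F)$. Put $E=\pi_*\cL$ and $\hat c_k=\hat c_k(E)$.

Let $p$ be a prime, and let $Q\in\ZZ_{(p)}[c_1,\dots,c_n]$ be homogeneous of weight $j\ge2$. If $\nu(Q)=0$ and $\kappa(Q)$ lies in the ideal $(n,j)$ of $\ZZ_{(p)}$, then
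\[
Q(\hat c_1,\dots,\hat c_n)=0\quad\text{in }\widehat H^{2j}(F)\otimes\ZZ_{(p)}.
\]
\end{proposition}

Until the end of its proof, all identities between characters are understood after localization at $p$. We often omit the symbol $\reg$.

The underlying class of $u_L$ is divisible by $d$, so $u_L$ is divisible by $d$ in $K_2(L)$. By (D4) we can choose $\beta\in K_2(L)$ with
\[
d\beta=u_L,\qquad \reg(\beta)=\hat c_1(\cL).
\]
Let $b=u/d\in H^2(L,\ZZ)$ be the underlying class. On $L\otimes_FL$, with its projections $\pi_1,\pi_2$, the element $\theta=\pi_2^*\beta-\pi_1^*\beta$ is killed by $d$. By Suslin's theorem on torsion in $K_2$ \cite{Su}, it is a single symbol $\{\zeta_d,\cdot\}$. Put $\Theta=\pi_{1*}\reg(\theta)$, a flat element of $\widehat H^2(L)$. Let $\sigma\in\widehat H^2(F)$ be the flat element given by the sign character of the covering $\pi$; it satisfies $2\sigma=0$.

We have $\pi^*E=\cL\otimes M$, where $M=\pi_{1*}(\pi_2^*\cL\otimes\pi_1^*\cL^{-1})$ is flat with finite monodromy and $\hat c_1(M)=\Theta+\pi^*\sigma$. Lemma \ref{lFlat} gives
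\begin{equation}\label{ePullChern}
\pi^*\hat c_k=\binom nk\beta^k+\binom{n-1}{k-1}(\Theta+\pi^*\sigma)\,\beta^{k-1}.
\end{equation}
If $p\nmid n$, the right side equals $\binom nk t^k$ with $t=\beta+(\Theta+\pi^*\sigma)/n$, by (D1). Then $\pi^*Q(\hat c)=0$, and the proposition follows by transfer. So from now on we assume that $p\mid n$.

We shall use divided powers of $\beta$. At the prime $2$ they depend on a presentation of $\beta$, but only in the following way. For a finite family $s=(s_1,\dots,s_r)$ of symbols in $K_2$ of a field containing $\CC$, put
\[
\gamma(s)=\prod_i(1+s_iz)=\sum_k\gamma_k(s)z^k\in K^M_*[z].
\]

\begin{lemma}\label{lDivided}
We have $\gamma_k(s)\gamma_l(s)=\binom{k+l}{k}\gamma_{k+l}(s)$. If two families $s,s'$ have the same sum, then $\gamma(s')=\gamma(s)(1+\eta z^2)$ for some $\eta\in\{-1\}\cdot K_3^M$.
\end{lemma}

\begin{proof}
We use $\{a,a\}=\{a,-1\}$ and $\{-1,-1\}=0$. They show that $s_i^2=0$, which gives the first assertion. They also show that the elements $1+\eta z^2$ form a subgroup $J$ of the units, and that
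\[
(1+\{a,c\}z)(1+\{a',c\}z)=(1+\{aa',c\}z)(1+\{a,a',c,-1\}z^2).
\]
The same holds in the second variable. So modulo $J$, the map $(a,c)\mapsto1+\{a,c\}z$ is bimultiplicative. It is trivial on the pairs $(a,1-a)$, and hence factors through $K_2$.
\end{proof}

Fix a presentation $s$ of $\beta$ as a sum of symbols, and put
\[
\gamma_k=\reg\gamma_k(s)\in\widehat H^{2k}(L),\qquad g_k=\pi_*\gamma_k\in\widehat H^{2k}(F),
\]
with $\gamma_k=0$ for $k<0$. Then $k!\,\gamma_k=\beta^k$, the underlying class of $\gamma_k$ is $b^{[k]}$, and $g_0=n$. The families $\pi_2^*s$ and $(\pi_1^*s,\theta)$ have the same sum. Apply Lemma \ref{lDivided}, then $\reg$, then $\pi_{1*}$. Since $\reg(\theta)\reg(\eta)=0$ by (D1), we get
\begin{equation}\label{ePullG}
\pi^*g_k=n\gamma_k+\Theta\gamma_{k-1}+\Xi\gamma_{k-2},
\end{equation}
where $\Xi=\pi_{1*}\reg(\eta)\in\widehat H^4(L)$ is flat.

\begin{lemma}\label{lPairs}
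For all $k\ge0$ we have $\pi_*(\Theta\gamma_k)=0$, $\pi_*(\Xi\gamma_k)=0$ and $\sigma g_k=0$.
\end{lemma}

\begin{proof}
Write $L\otimes_FL=L\times L'$, where $L'$ parametrizes ordered pairs of distinct points in the fibres of $\pi$. Let $\tau$ be the involution exchanging the two points, and let $F'\subset L'$ be its fixed algebra. Denote by $f$ and $\rho$ the coverings given by $L'/F'$ and $F'/F$. Pull $\beta$ and $b$ back to $L'$ by $\pi_1$. Then $b$ is $\tau$-invariant and $\theta=\tau\beta-\beta$. As $\theta$ vanishes on the factor $L$,
\[
\pi_*(\Theta\gamma_k)=\rho_*f_*(\theta\cup b^{[k]}).
\]
We show that $f_*(\theta\cup b^{[k]})=0$ on each factor of $F'$. Where $f$ is split, the two sheets cancel, because $\tau\theta=-\theta$.

Otherwise the covering is obtained by adjoining $x=\sqrt a$. The norm of $\beta$ restricts to $2\beta+\theta$, which is divisible by $2$. A Brauer class split by $\sqrt a$ is the class of a quaternion algebra $(a,c)$. So the norm of $\beta$ has the form $\{a,c\}+2w$, with $c$ and $w$ defined over $F'$. The element $\chi=\beta-\{x,c\}-w$ satisfies $2\chi=-\theta$, so it is torsion. We obtain
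\[
\theta=\{-1,c\}+\tau\chi-\chi,\qquad b=x\cup c+w .
\]
The term $(\tau\chi-\chi)\cup b^{[k]}$ has transfer zero, because $b$ is invariant. Since $c\cup c=0$, we have $\{-1,c\}\cup b^{[k]}=\{-1,c\}\cup w^{[k]}$. This element comes from $F'$ and is killed by $2$, so its transfer is zero too. This proves the first formula.

The second formula follows by applying $\pi_*$ to \eqref{ePullG}, since $\pi_*\pi^*g_k=ng_k$.

The third is trivial if $p$ is odd. If $p=2$, then $n$ is even. Counting inversions shows that $\sigma=\rho_*\sigma'$, where $\sigma'$ is the sign character of $f$. The underlying class of $\rho^*g_k$ is $n\,u^{[k]}/d^k=\frac n2f_*b^{[k]}$. As $f^*\sigma'=0$, the projection formula gives $\sigma'\cdot\rho^*g_k=0$, and hence $\sigma g_k=0$.
\end{proof}

\begin{lemma}\label{lLinear}
There are elements $\epsilon_k\in\widehat H^{2k}(F)$, with $n\epsilon_k=0$ and with $\epsilon_k=0$ for $k>n$, such that for every $Q$ homogeneous of weight $j\ge1$
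\[
Q(\hat c_1,\dots,\hat c_n)=\kappa(Q)\,\epsilon_j+\frac{j!\,\nu(Q)}{n}\,g_j .
\]
The coefficient of $g_j$ lies in $\ZZ_{(p)}$.
\end{lemma}

\begin{proof}
By \eqref{ePullG} and Lemmas \ref{lDivided} and \ref{lPairs},
\begin{equation}\label{eProduct}
g_kg_l=\pi_*(\gamma_k\cdot\pi^*g_l)=n\binom{k+l}{k}g_{k+l}.
\end{equation}
For $1\le k\le n$ put
\[
r_k=\frac{k!}{n}\binom nk=\frac{(n-1)!}{(n-k)!},\qquad \epsilon_k=\hat c_k-r_kg_k .
\]
Comparing \eqref{ePullChern} with \eqref{ePullG}, we find
\[
\pi^*\epsilon_k=r_k\,(\pi^*\sigma\cdot\gamma_{k-1}-\Xi\gamma_{k-2}).
\]
Thus $\epsilon_k$ is flat, and $\epsilon_k\epsilon_l=0$. By Lemma \ref{lPairs}, $\epsilon_kg_l=\pi_*(\pi^*\epsilon_k\cdot\gamma_l)=0$ for all $l\ge0$. For $l=0$ this says $n\epsilon_k=0$. For a monomial of weight $j$ with at least two factors, \eqref{eProduct} now gives
\[
\prod_i\hat c_{k_i}=\prod_i r_{k_i}g_{k_i}=\frac{j!}{n}\prod_i\binom n{k_i}\cdot g_j ,
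\]
with an integer coefficient. For the monomial $c_j$ the assertion is the definition of $\epsilon_j$.
\end{proof}

Let $S_j$ denote the $j$-th power sum of the Chern roots, written as a polynomial in the Chern classes.

\begin{lemma}\label{lNewton}
For $j\ge2$ we have $\hat S_j(E)=\pi_*(\beta^j)$.
\end{lemma}

\begin{proof}
We may replace $F$ by an extension of degree prime to $p$. Then each factor of $L$ can be reached from $F$ by a chain of cyclic extensions of degree $p$. Since $S_j$ is additive, it suffices to prove
\[
\hat S_j(f_*E')=f_*\hat S_j(E')
\]
for one step $f$ of such a chain, say $F_1/F_0$. Here $E'$ is the direct image of $\cL$ over $F_1$. Let $r$ be its rank.

Consider the universal case, the covering $f:\B\GL_r^{\,p}\to\B(\GL_r\wr\ZZ/p)$. The class $D=S_j(f_*E')-f_*S_j(E')$ satisfies $f^*D=0$. Let $y$ be the first Chern class of a faithful character of $\ZZ/p$. Its circle bundle is the mapping torus of the cyclic shift on $\B\GL_r^{\,p}$. The fibre of this mapping torus has no odd cohomology, so by the Wang sequence $D$ vanishes on the circle bundle. By the Gysin sequence, $D=y\cup w$ for a class $w$ of degree $2j-2>0$.

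The class $f^*w$ is a $\ZZ/p$-invariant polynomial in the Chern classes of the $p$ conjugates of $E'$. In $H^*(F_1,\ZZ)$ these conjugates all have the same Chern classes, namely $\binom rk(u/d)^k$. A free orbit of monomials therefore contributes a multiple of $p$. An invariant monomial contributes a $p$-th power, which is a multiple of $p$ by Lemma \ref{lIntegral}(2). Hence $f^*w=pw'$ in $H^*(F_1,\ZZ)$. Taking transfers and cancelling $p$, we get $w=f_*w'$ in $H^*(F_0,\ZZ)$. Now $\hat y$ is flat and $f^*\hat y=0$. By (D1)--(D3),
\[
\hat D=\hat y\cup f_*w'=f_*(f^*\hat y\cup w')=0. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{pSecondary}]
For $2\le j\le n$ we have $\kappa(S_j)=\pm j$ and $\nu(S_j)=n$. Lemmas \ref{lLinear} and \ref{lNewton} give $\pm j\epsilon_j+j!\,g_j=j!\,g_j$. So $\epsilon_j$ is killed by both $n$ and $j$, and $Q(\hat c)=\kappa(Q)\epsilon_j=0$.
\end{proof}

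\begin{corollary}\label{cEven}
Let $Y=V^\circ/\PGL_n$ and $j\ge2$. The image of $H^{2j}(\B\PGL_n,\ZZ)$ in $H^{2j}(Y,\ZZ)$ lies in $N^2H^{2j}(Y,\ZZ)$.
\end{corollary}

\begin{proof}
Let $x\in H^{2j}(\B\PGL_n,\ZZ)$. A nonzero multiple of $x$ is a polynomial in Chern classes of representations. So $\iota(x)$ is defined, and we have to show that it vanishes.

Let $Q$ be the pull-back of $x$ to $\B\GL_n$. This polynomial does not change when the universal bundle is tensored with a line bundle, say of first Chern class $t$. Therefore $\nu(Q)=0$. If $j\le n$, only the monomials $c_j$ and $c_1c_{j-1}$ contribute to the coefficient of $t\,c_{j-1}$ after tensoring. The first contributes $(n-j+1)\kappa(Q)$, and the second a multiple of $n$. Hence $n$ divides $(j-1)\kappa(Q)$, and $\kappa(Q)\in(n,j)$.

Let $L$ be a maximal \'etale subalgebra of the generic algebra over $K$. It reduces the generic torsor to the normalizer of a maximal torus. Torsors under the normalizer lying over $L$ come from $H^1(K,R_{L/K}\mathbb G_m/\mathbb G_m)=\mathrm{Br}(L/K)$. This group is killed by $n$, so its elements come from the $n$-torsion of the torus. Thus the generic torsor reduces to the finite group $H=(\mu_n\wr\mathfrak S_n)/\mu_n$. In other words, $V^\circ/H\to Y$ has a rational section. On $\B H$ the class $x$ is a Bockstein. Pulling back along the section, Lemma \ref{lConiveau} and (D3) show that $\iota(x)=\pm\hat x$, where $\hat x$ is evaluated on the resulting flat $\PGL_n$-bundle over $K$.

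Choose $u\in K_2(K)$ lifting the obstruction class of $\mu_n\wr\mathfrak S_n\to H$, and let $\cN$ be the line bundle with connection given by $\reg(u)$. As in Section \ref{sDetection}, the $H$-bundle and $\cN$ come from a bundle under $((\mu_n\wr\mathfrak S_n)\times\CC^*)/\mu_n$. This group is a finite covering of $H\times\CC^*$, so the bundle inherits a connection. The associated vector bundle is $E=\pi_*\cL$ with $\cL^n=\pi^*\cN$, and its projectivization is our flat bundle. By (D3), $\hat x=Q(\hat c(E))$. This is zero by Proposition \ref{pSecondary}, applied at every prime.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tConiveau}]
We may assume $i\ge2$. Choose $V$ so large that $H^i(Y,\ZZ)=H^i(\B\PGL_n,\ZZ)$ and that $K$ is purely transcendental over $\CC(X)$. The resulting rational map $Y\dashrightarrow X$ is defined on an open set $Y'$ whose complement has codimension at least two.

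Let $x\in H^i(X,\ZZ)$ be torsion modulo $N^2$. Resolve the rational map, pull $x$ back, and push it forward to $Y$. This gives a class $x'\in H^i(\B\PGL_n,\ZZ)$ which agrees with $x$ on $Y'$. Galois cohomology injects under purely transcendental extensions, so by Lemma \ref{lConiveau} it suffices to show that $\iota(x')=0$.

For $i=2$ we have $x'=0$. For even $i\ge4$ we apply Corollary \ref{cEven}. For odd $i$ the class $x'$ is torsion, so it is the Bockstein of some $e\in H^{i-1}(\B\PGL_n,\ZZ/m)$. The generic value of $e$ is $\pm\iota(x')$. It is unramified because it comes from $X$, and so it is zero by Theorem \ref{tDetection}.

The last assertion of the theorem follows by applying $\iota$ to the Bockstein of a class with coefficients in $\ZZ/m$.
\end{proof}

\section{Stable cohomology of $\PSL_n(\FF_q)$}\label{sFinite}

\begin{theorem}\label{tFinite}
Suppose that $\PSL_n(\FF_q)$ is simple, and let $\ell$ be a prime not dividing $q$.
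\begin{enumerate}
\item If $\ell\nmid\gcd(n,q-1)$, then $H^i_{\st}(\PSL_n(\FF_q),\ZZ/\ell)=0$ for all $i>0$.
\item If $0<v_\ell(n)<v_\ell(q-1)$, then $H^i_{\st}(\PSL_n(\FF_q),\ZZ/\ell)=0$ for $i\ne0,2$. In degree two it is $\ZZ/\ell$, generated by the class of the central extension $\SL_n(\FF_q)$.
\end{enumerate}
In both cases $H^i_{\nr}(\PSL_n(\FF_q),\ZZ/\ell)=0$ for all $i>0$. If $q\equiv1\bmod n^2$, this covers every prime $\ell\nmid q$.
\end{theorem}

Part (1) is a quick consequence of Quillen's work and is close to the results of \cite{BPT}. The substance is in part (2).

Fix an embedding $\overline\FF_q^{\,*}\subset\CC^*$, and let $W$ be the Brauer lift of the standard representation of $\GL_n(\FF_q)$. It is a virtual complex representation of dimension $n$, fixed by the Adams operation $\psi^q$. By Quillen \cite[Theorem 4]{Qu}, $H^*(\GL_n(\FF_q),\ZZ/\ell)$ has a basis consisting of the monomials in classes
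\[
c_j=c_j(W)\in H^{2j},\qquad e_j\in H^{2j-1}\qquad(1\le j\le n,\ \ \ell\mid q^j-1)
\]
in which each $e_j$ occurs at most once. The integral Bockstein of $e_j$ is $\pm\frac{q^j-1}{\ell}c_j(W)$. We recall the construction of $e_j$, in a twisted form, in the proof of Lemma \ref{lGenerators}.

\begin{lemma}\label{lSL}
The ring $H^*(\SL_n(\FF_q),\ZZ/\ell)$ is generated by the restrictions of those $c_j$ and $e_j$ with $j\ge2$.
\end{lemma}

\begin{proof}
Let $C$ be the largest $\ell$-quotient of $\FF_q^*$, and let $G'$ be the kernel of $\det:\GL_n(\FF_q)\to C$. If $C\neq1$, then $c_1$ and $e_1$ come from generators of $H^*(C)$. By Quillen's theorem $H^*(\GL_n(\FF_q))$ is a free $H^*(C)$-module. The Eilenberg--Moore spectral sequence then shows that $H^*(G')$ is generated by the $c_j,e_j$ with $j\ge2$. This is also true if $C=1$.

The quotient $G'/\SL_n(\FF_q)$ has order prime to $\ell$, so it remains to see that it acts trivially on $H^*(\SL_n(\FF_q))$. It is enough to represent it by elements centralizing a Sylow $\ell$-subgroup $P$ of $\SL_n(\FF_q)$. An irreducible summand of the $P$-module $\FF_q^n$ has $\ell$-power dimension over its field of endomorphisms. Let the elements of order prime to $\ell$ in that field act on the summand, and trivially on a complement. Their determinants exhaust the prime-to-$\ell$ part of $\FF_q^*$.
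\end{proof}

\begin{proof}[Proof of Theorem \ref{tFinite}(1)]
Dividing by a central subgroup of order prime to $\ell$ changes neither the cohomology modulo $\ell$ nor the Sylow $\ell$-subgroup, and the latter detects stable cohomology. So we may work with $\SL_n(\FF_q)$. The $c_j$ are reductions of torsion classes, and vanish stably by Lemma \ref{lIntegral}. For $j\ge2$ the Bockstein of $e_j$ is algebraic of codimension $j$, so $e_j$ vanishes stably by Lemma \ref{lConiveau}.
\end{proof}

We now assume the hypothesis of (2). Put
\[
m=\ell^{v_\ell(n)},\qquad h=(q-1)/m,
\]
so that $\ell\mid h$. As in the last proof, we may replace $\PSL_n(\FF_q)$ by $G=\SL_n(\FF_q)/\mu_m$. Let $\alpha\in H^2(G,\ZZ/m)$ be the extension class. The group $\widehat G=(\SL_n(\FF_q)\times\CC^*)/\mu_m$ has the character $\cN=z^m$ and the virtual representation $E=W\otimes z$. They satisfy
\begin{equation}\label{eAdams}
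\psi^qE=E\otimes\cN^h .
\end{equation}
Write $u=c_1(\cN)$ and $c_k=c_k(E)$. The difference of the $j$-th Chern classes of the two sides of \eqref{eAdams} is given by the polynomial
\[
R_j=q^jc_j-\sum_{k=0}^j\binom{n-k}{j-k}c_k\,(hu)^{j-k},
\]
all of whose coefficients are divisible by $\ell$.

\begin{lemma}\label{lGenerators}
The ring $H^*(\B\widehat G,\ZZ/\ell)$ is generated by $u$, the $c_j$, and classes $\tilde e_j$ of degree $2j-1$, for $2\le j\le n$. The integral Bockstein of $\tilde e_j$ is $\pm R_j/\ell$.
\end{lemma}

\begin{proof}
Let $Z=\B\mathrm U\times\B\CC^*$ carry the universal pair $(E,\cN)$, with $E$ of virtual rank $n$. The two sides of \eqref{eAdams} define a map $Z\to\B\mathrm U\times\B\mathrm U$. Let $\Phi\to Z$ be the homotopy pull-back of the diagonal.

The class $c_j\otimes1-1\otimes c_j$ lifts uniquely to the integral cohomology of $\B\mathrm U\times\B\mathrm U$ relative to the diagonal. Its pull-back to $H^{2j}(Z,\Phi;\ZZ)$ maps to $R_j\in H^{2j}(Z,\ZZ)$. Since $\ell\mid R_j$ and $Z$ has no odd cohomology, this relative class is, modulo $\ell$, the coboundary of a unique $\tilde e_j\in H^{2j-1}(\Phi,\ZZ/\ell)$. To find its Bockstein, write a relative cocycle as $\ell v+\delta w$, where $v$ represents $R_j/\ell$. Then $w|_\Phi$ represents $\tilde e_j$, and $\delta w=-\ell v$ on $\Phi$.

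By \eqref{eAdams}, the map $\B\widehat G\to Z$ lifts to $\Phi$. We pull back the $\tilde e_j$ along such a lift. Over the base point of $\B\CC^*$, the space $\Phi$ is Quillen's $F\Psi^q$, and the construction above is his definition of $e_j$. The Brauer lift factors through $F\Psi^q$ uniquely up to homotopy, because the classifying space of a finite group has no odd $K$-theory. Hence $\tilde e_j$ restricts to $e_j$ on $\SL_n(\FF_q)$. Now apply Lemma \ref{lSL} and the Leray--Hirsch theorem to $\B\SL_n(\FF_q)\to\B\widehat G\to\B\CC^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tFinite}(2)]
Let $T$ be a $G$-torsor over $F$, and choose $u\in K_2(F)$ lifting $\alpha(T)$. As before, we get a $\widehat G$-bundle with connection lifting $T$, with $\hat c_1(\cN)=\reg(u)$.

We claim that all $\tilde e_j$ vanish on this bundle, and that $u^{[j]}/m^{j-1}$ is integral at $\ell$ for every $j\ge1$. Both claims can be checked over an extension of $F$ of degree prime to $\ell$. So we may assume that $T$ reduces to $P/\mu_m$, where $P$ is a Sylow $\ell$-subgroup of $\SL_n(\FF_q)$.

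Since $\ell^2\mid q-1$, we can take $P$ to consist of monomial matrices. On $P$, the Brauer lift is the complex monomial representation obtained by lifting the entries, and it has determinant one. Therefore $E=\pi_*\cL$ for a covering $\pi$ of degree $n$, and
\[
\cL^{q-1}=\pi^*\cN^h,\qquad \det E=\cN^{n/m}
\]
as bundles with connection. In particular $c_1(\cL)=u/m$. The transfer of $c_1(\cL)^{[j]}$ is $n\,u^{[j]}/m^j$, which proves the second claim.

For the first claim, let $Q_j\in\ZZ_{(\ell)}[c_1,\dots,c_n]$ be obtained from $R_j/\ell$ by substituting $u=\frac mnc_1$. Then
\[
\ell\,\nu(Q_j)=\binom nj\Bigl(q^j-\sum_{k=0}^j\binom jk(q-1)^{j-k}\Bigr)=0,\qquad
\kappa(Q_j)=\frac{q^j-1}{\ell}\in n\ZZ_{(\ell)} .
\]
By (D3) and Lemma \ref{lGenerators}, the image of $\tilde e_j$ in $\widehat H^{2j}(F)\otimes\ZZ_{(\ell)}$ is $\pm Q_j(\hat c(E))$. This vanishes by Proposition \ref{pSecondary}. By Lemma \ref{lIntegral}(1), $\tilde e_j=0$ in $H^{2j-1}(F,\ZZ/\ell)$.

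Now let $\xi\in H^i(G,\ZZ/\ell)$. By Lemma \ref{lGenerators} and the first claim, $\xi(T)$ is the reduction of a fixed integral polynomial in $u$ and the classes $c_k(E)=\binom nk(u/m)^k$. So $\xi(T)=0$ if $i$ is odd. If $i=2j$, then
\[
\xi(T)=\lambda u^{[j]}\bmod\ell,
\]
with $\lambda\in\QQ$ independent of $T$ and $u$.

As $\ell m\mid q-1$, there are two matrices in $\SL_m(\FF_q)$ with commutator $\zeta_m$. Take the block sum of $n/m$ copies of each. As in Section \ref{sDetection}, they define a torsor $T_0$ over $\CC(a_1,b_1,\dots,a_j,b_j)$ for which $\alpha(T_0)$ has the two lifts
\[
\{a_1,b_1\}\qquad\text{and}\qquad\{a_1,b_1\}+m\sum_{k=2}^j\{a_k,b_k\}.
\]
Let $j\ge2$. The first lift shows that $\xi(T_0)=0$. The second then shows, as in \eqref{eTest}, that $\lambda m^{j-1}\in\ell\ZZ$. By the second claim, $\xi(T)=0$ for every $T$.

For $j=1$ the same test shows that $\lambda$ is an integer, so $\xi$ is stably a multiple of $\alpha\bmod\ell$. The value $a_1\cup b_1$ of this class on $T_0$ is nonzero and ramified. This completes the proof.
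\end{proof}

\end{document}
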